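\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{exa}[prop]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\fo}{\mathfrak o}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}

\title[Anosov Reeb flows and homotopy groups]{Anosov Reeb flows on cosphere bundles\\ and homotopy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if the cosphere bundle of a closed manifold of dimension $n\geq 3$ carries an Anosov Reeb flow, then the manifold is aspherical and its fundamental group is Gromov hyperbolic, with boundary $S^{n-1}$. Moreover, any two Anosov Reeb flows on this cosphere bundle are orbit equivalent. This extends theorems of Klingenberg and Gromov from geodesic flows to all Reeb flows of the standard contact structure. No convexity is assumed.
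\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}

Which contact manifolds carry an Anosov Reeb flow, and does the contact structure determine such a flow up to orbit equivalence? The basic case is the cosphere bundle $S^*M$ of a closed manifold $M$, with its standard contact structure. As far as we know, every known Anosov Reeb flow in dimension at least five is, up to finite covers, a Reeb flow on such a bundle. The Reeb flows on $S^*M$ are the characteristic flows of the fiberwise starshaped hypersurfaces $\Sigma\subset T^*M$. Riemannian and Finsler geodesic flows correspond to fiberwise convex $\Sigma$.

The convex case is classical. Klingenberg \cite{Kli} proved that a metric with Anosov geodesic flow has no conjugate points. Hence $M$ is aspherical, and he also showed that the non-trivial abelian subgroups of $\pi_1(M)$ are infinite cyclic. It is now known that $\pi_1(M)$ is Gromov hyperbolic \cite{Ebe,Rug,Kni}. The absence of conjugate points was extended to Anosov levels of convex Hamiltonians in \cite{PP}. Gromov \cite{Gro3} showed that the geodesic flows of any two negatively curved metrics on $M$ are orbit equivalent. These results rest on convexity: the exponential map is a covering, and the lifted orbits minimize length. Neither property is available for a general Reeb flow.

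Without convexity, the picture is complete for $3$-dimensional cosphere bundles, by Ghys' classification of Anosov flows on circle bundles \cite{Ghy}. More generally, Barthelm\'e, Mann and Bowden \cite{BM} proved that on a closed $3$-manifold the contact structure determines an Anosov Reeb flow up to orbit equivalence. These arguments use that the stable and unstable foliations have codimension one. In higher dimensions, the closest earlier work is that of Macarini and Paternain \cite{MP}. They observed that for an Anosov Reeb flow the differential of positive equivariant symplectic homology vanishes, and deduced homological obstructions and orbit counts. We know of no earlier result above dimension three which gives hyperbolicity of the fundamental group, or orbit equivalence, for all Anosov Reeb flows of a contact structure.

We answer the question of orbit equivalence for all cosphere bundles, and show that the classical restrictions on $M$ persist. Our starting point is an argument of Shelukhin and Zhang \cite{SZ}, which builds on \cite{BH84,Tai}. They use the homogeneity of the mean index to find a component of the free loop space which, in low degrees, looks like a single critical circle. They then compare this circle with the homotopy groups of $M$ through the evaluation fibration, reach a contradiction, and obtain infinitely many closed geodesics. For an Anosov Reeb flow we make the same comparison in every component, and use its outcome as structural information. The contractible component shows that $M$ is aspherical. The other components show that each non-trivial deck transformation has exactly one axis among the lifted orbits. This uniqueness, together with a parity count of Reeb chords, takes the place of convexity.

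\subsection{Main results}

Throughout, $M$ is a closed connected smooth manifold of dimension $n\geq3$, with fundamental group $G$ and universal cover $X$. Since $n\geq 3$, we have $\pi_1(S^*M)=G$. Closed orbits are oriented, and are not assumed to be simple.

\begin{thm}\label{thm: topology}
Suppose that $S^*M$ carries an Anosov Reeb flow. Then $M$ is aspherical, and $G$ is Gromov hyperbolic with boundary homeomorphic to $S^{n-1}$. The flow has no contractible closed orbit, and has exactly one closed orbit in each non-trivial free homotopy class.
\end{thm}

\begin{rmk}
Pulling back an Anosov contact form by a contactomorphism of $S^*M$ gives another one, and in general destroys fiberwise convexity. We do not know whether every Anosov Reeb flow on $S^*M$ is conjugate to a Finsler flow. Nor do we claim that $M$ in Theorem \ref{thm: topology} carries a metric with Anosov geodesic flow.
\end{rmk}

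Write $\partial^2X$ for the space of ordered pairs of distinct points of the Gromov boundary $\partial X$. An \emph{orbit equivalence} is a homeomorphism that maps oriented orbits onto oriented orbits.

\begin{thm}\label{thm: equivalence}
Lift an Anosov Reeb flow on $S^*M$ to $S^*X$. Its orbits project to uniform quasi-geodesics in $X$, and taking endpoints defines a $G$-equivariant homeomorphism from the orbit space onto $\partial^2X$. Any two Anosov Reeb flows on $S^*M$ are orbit equivalent, by a homeomorphism inducing the identity on $G$.
\end{thm}

\begin{cor}
If $M$ carries a metric of negative sectional curvature, then every Anosov Reeb flow on $S^*M$ is orbit equivalent to its geodesic flow.
\end{cor}

\begin{proof}
The geodesic flow is itself an Anosov Reeb flow, so Theorem \ref{thm: equivalence} applies.
\end{proof}

\begin{exa}
Let $N$ be a closed hyperbolic $4$-manifold. By Theorem \ref{thm: topology}, there is no Anosov Reeb flow on $S^*M$ when $M$ is $N\times S^2$ or $N\#\mathbb CP^2$, although $G$ is hyperbolic in both cases. The same holds for the aspherical manifolds $N\times N$ and $N\times S^1$, and for $3$-manifolds with Sol geometry. It also holds whenever $M$ is aspherical and $G$ is hyperbolic with non-spherical boundary; see \cite{DJ} for such groups. In all these cases $G$ has exponential growth, so every Reeb flow on $S^*M$ has positive topological entropy \cite{MS}.
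\end{exa}

\section{Preliminaries}

Realize the contact form as the restriction of the Liouville form to a fiberwise starshaped hypersurface $\Sigma=\partial W\subset T^*M$. (The antipodal map exchanges the two co-orientations, so nothing is lost.) Let $\xi$ be the contact structure and $\vp^t$ the Reeb flow, which we assume to be Anosov. In particular, all closed orbits are hyperbolic. Fix a Riemannian metric on $M$ whose open unit codisc bundle contains $W$.

\subsection{Mean index and homotopy groups}

In this subsection and the next, $M$ is oriented. The vertical subbundle $V\subset\xi$, tangent to the fibers of $\Sigma\to M$, is then an oriented Lagrangian subbundle. Along a closed orbit $\gamma$ we trivialize $\xi$ so that $V$ is constant. This defines the Conley--Zehnder index $\mu(\gamma)$ and the mean index $\Delta(\gamma)$. The following observation is due to Macarini and Paternain \cite{MP}.

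\begin{prop}\label{prop: index}
There is a homomorphism $\mathfrak m:G\to\Z$ such that $\mu(\gamma)=\Delta(\gamma)=\mathfrak m([\gamma])$ for every closed orbit $\gamma$.
\end{prop}

\begin{proof}
The strong unstable bundle $E^u\subset\xi$ is a continuous invariant Lagrangian subbundle. Let $\mathfrak m\in H^1(\Sigma;\Z)=\operatorname{Hom}(G,\Z)$ be its Maslov class relative to $V$. The mean index is the asymptotic Maslov index, per period, of any Lagrangian subspace transported by the linearized flow. Transporting $E^u$ gives $\Delta(\gamma)=\mathfrak m([\gamma])$. For a hyperbolic orbit $\mu=\Delta$.
\end{proof}

Let $\cL_\al M$ be the component of the free loop space corresponding to a conjugacy class $\al$ of $G$, and let $\cL_0M$ be the component of contractible loops. Choose a base loop in $\cL_\al M$, representing $a\in G$, and let $C_a$ be the centralizer of $a$.

\begin{prop}[\cite{Tai,SZ}]\label{prop: les}
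Evaluation at the base point gives an exact sequence
\[
\cdots\to\pi_{m+1}(M)\xrightarrow{1-a}\pi_{m+1}(M)\to\pi_m(\cL_\al M)\to\pi_m(M)\to\cdots,
\]
which ends with $\pi_2(M)\to\pi_1(\cL_\al M)\to C_a\to1$.
\end{prop}

\subsection{Floer homology}

Let $SH^{+,\al}_*(W;\cF)$ be the positive symplectic homology of $W$ in the class $\al$, with coefficients in a local system $\cF$ on $\cL_\al M$. It is graded using the vertical polarization. We use the following known results.

\smallskip
\noindent(F1) \emph{The Viterbo isomorphism} \cite{Vit,AS,Abo}; see \cite{AFO,BDHO} for local coefficients. There is a rank-one local system $\eta$ on $\cL M$, with holonomy in $\{\pm1\}$, such that
\[
SH^{+,\al}_*(W;\cF)\cong
\begin{cases}
H_*(\cL_\al M;\cF\otimes\eta),&\al\neq0,\\
H_*(\cL_0M,M;\cF\otimes\eta),&\al=0.
\end{cases}
\]

\smallskip
\noindent(F2) \emph{Generators} \cite{CFHW,BO09}. The group $SH^{+,\al}_*(W;\cF)$ is the homology of a complex to which each closed orbit $\gamma$ in the class $\al$ contributes two copies of the stalk of $\cF$, in degrees $\mu(\gamma)$ and $\mu(\gamma)+1$. If $\gamma$ is the only such orbit and $\cF$ consists of $\F_2$-vector spaces, then this homology is $H_{*-\mu(\gamma)}(S(\gamma);\cF)$. Here $S(\gamma)$ is the circle of rotations of $\gamma$.

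\smallskip
\noindent(F3) \emph{Equivariant homology.} Suppose that all closed orbits have even index. Then the rational positive equivariant symplectic homology $SH^{S^1,+,\al}_*$ has a basis consisting of the closed orbits in the class $\al$, graded by $\mu$ \cite{Gut}. Moreover, there is a Gysin sequence \cite{BO13}
\[
\cdots\to SH^{S^1,+,\al}_{j-1}\to SH^{+,\al}_j(W;\Q)\to SH^{S^1,+,\al}_j\to SH^{S^1,+,\al}_{j-2}\to\cdots.
\]

\smallskip
\noindent(F4) \emph{Weber's theorem} \cite{Web}. Let $\ell(\al)$ be the least length of a loop in the class $\al\neq0$. Let $H$ be a smooth Hamiltonian with compact support in the open unit codisc bundle, such that $H\leq-\ell(\al)$ on the zero section. Then $H$ has a $1$-periodic orbit in the class $\al$.

\smallskip
\noindent(F5) \emph{Chords} \cite{AS,MS}. Let $p\neq q$ be points of $M$, and let $\mathcal P$ be a component of the space of paths from $p$ to $q$. Suppose that the Reeb chords between the fibers $\Sigma_p$ and $\Sigma_q$ that project into $\mathcal P$ are non-degenerate. Then they form a basis of a complex over $\F_2$ with homology $H_*(\mathcal P;\F_2)$.

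\subsection{Anosov flows and hyperbolic groups}

Let $\tS$ be the universal cover of $\Sigma$, and let $\pi:\tS\to X$ be the projection. We write $\vp^t$ for the lifted flow, and $d$ for lifted Riemannian distances on $\tS$ and on $X$. We say that $g\in G$ \emph{translates} an orbit $\fo\subset\tS$ \emph{by} $\tau$ if $gy=\vp^\tau y$ for all $y\in\fo$. If $\tau>0$, we call $\fo$ an \emph{axis} of $g$.

The flow on $\Sigma$ preserves a volume form, so it is transitive. We need three standard properties of transitive Anosov flows \cite{Bow,FH}, which we state on $\tS$.

\smallskip
\noindent(H1) \emph{Transitivity.} Given $\delta,L>0$, there is $L'$ with the following property. For all $y,y'\in\tS$ there are $w\in\tS$, $S\in[L,L']$ and $g\in G$ such that $d(w,y)\leq\delta$ and $d(\vp^Sw,gy')\leq\delta$.

\smallskip
\noindent(H2) \emph{Closing.} Given $\eps>0$, there are $\delta>0$ and $L\geq2$ with the following property. Let $k\in\{1,2\}$ and $g\in G$. Suppose that $T_i\geq L$ and $d(\vp^{T_i}y_i,y_{i+1})\leq\delta$ for $1\leq i\leq k$, where $y_{k+1}=gy_1$. Then $g$ translates some orbit $\fo$ by a time within $1$ of $\sum T_i$, and there are $z_i\in\fo$ with $d(\vp^tz_i,\vp^ty_i)\leq\eps$ for $0\leq t\leq T_i$.

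\smallskip
\noindent(H3) \emph{Exponential closeness.} There is $\lambda>0$, and for each $\rho>0$ there is $\eps_0>0$, with the following property. If $d(\vp^ty,\vp^ty')\leq\eps_0$ for $0\leq t\leq T$, then for some $s$ with $|s|\leq\rho$,
\begin{equation}\label{eq: tube}
d(\vp^ty,\vp^{t+s}y')\leq\rho\,e^{-\lambda\min(t,T-t)}\qquad(0\leq t\leq T).
\end{equation}

\smallskip
Finally, we recall some facts from \cite{GroH,BH,Bri}. Loops of bounded length in $X$ bound Lipschitz discs of bounded area. If there is $K$ such that every smooth loop of length $l$ in $X$ bounds a Lipschitz disc of area at most $K(l+1)$, then $G$ and $X$ are Gromov hyperbolic. In that case quasi-geodesics stay uniformly close to geodesics (the Morse lemma). If moreover $G$ is not virtually cyclic, then the pairs $(g^-,g^+)$ of repelling and attracting fixed points of its elements of infinite order are dense in $\partial^2X$.

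\section{Proof of main results}

In Sections \ref{sec: closed}--\ref{sec: hyp} we assume that $M$ is oriented. Passing to the orientation cover changes neither $X$ nor the lifted flow, so all conclusions about these hold in general.

\subsection{Closed orbits}\label{sec: closed}

\begin{prop}\label{prop: axes}
The manifold $M$ is aspherical, and the lifted flow has no closed orbits. Every $g\neq1$ has exactly one axis $\fo_g$, which it translates by a time $T(g)\leq\inf_{x\in X}d(x,gx)$.
\end{prop}

\begin{proof}
\emph{Step 1: all indices vanish.} Let $\al\neq0$. By (F1), $SH_0^{+,\al}(W;\F_2)\neq0$. By (F2), the class $\al$ therefore contains a closed orbit of index $0$ or $-1$. Hence the homomorphism $\mathfrak m$ of Proposition \ref{prop: index} takes its values in $\{0,-1\}$, and so it is trivial. Thus every closed orbit has index $0$.

\emph{Step 2: counting orbits.} By (F3), the equivariant homology is concentrated in degree $0$. The Gysin sequence then shows that the number of closed orbits in any class $\al$ equals $\dim SH_0^{+,\al}(W;\Q)$. We compute this dimension by (F1). For $\al\neq0$ it is at most $1$, since $\cL_\al M$ is connected and $\eta$ has rank one. With Step 1, each non-trivial class contains exactly one closed orbit. For $\al=0$ the dimension is $0$, since $\cL_0M$ is connected and $M$ is non-empty. So no closed orbit is contractible, that is, the lifted flow has no closed orbits.

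\emph{Step 3: the contractible component.} By Step 2, (F1) and (F2), the homology of the pair $(\cL_0M,M)$ vanishes with all local coefficients. In particular $\pi_1(M)\to\pi_1(\cL_0M)$ is onto. It is also injective, since evaluation is a retraction. Applying Whitehead's theorem to the universal covers, we see that $M\to\cL_0M$ is a weak equivalence. For $a=1$, Proposition \ref{prop: les} gives exact sequences
\[
0\to\pi_{m+1}(M)\to\pi_m(\cL_0M)\to\pi_m(M)\to1\qquad(m\geq1),
\]
in which the map to $\pi_m(M)$ is now an isomorphism. Hence $M$ is aspherical. (This implication from the absence of contractible orbits is also contained in \cite{BDHO}.)

\emph{Step 4: the other components.} Let $\gamma$ be the closed orbit in a class $\al\neq0$, and take its projection as the base loop. Write $\gamma=\beta^r$ with $\beta$ simple, and let $a=b^r$ and $b$ be the corresponding elements of $G$. As in \cite{SZ}, the generator of $\pi_1(S(\gamma))$ is the rotation by $1/r$ of the period, and evaluation maps it to $b$.

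By Proposition \ref{prop: les}, the map $\pi_1(\cL_\al M)\to C_a$ is onto. Let $\cF$ be the local system obtained by pulling back the regular representation $\F_2[C_a]$. Then (F1) and (F2) give
\[
\F_2=H_0(\cL_\al M;\cF)\cong H_0(S(\gamma);\cF)=\F_2[C_a/\langle b\rangle].
\]
Therefore $C_a=\langle b\rangle$.

The lift $\fo$ of $\gamma$ through the base point is an axis of $a$, and it is preserved by $b$. Let $\fo'$ be another axis of $a$. It also projects to $\gamma$, so $\fo'=h\fo$ for some $h\in G$, and $a$ translates both orbits by the period of $\gamma$. Then $a$ and $h^{-1}ah$ agree on $\fo$. Since $G$ acts freely, $h\in C_a=\langle b\rangle$, and hence $\fo'=\fo$. By conjugation, every $g\neq1$ has exactly one axis.

\emph{Step 5: the period.} Let $\varrho$ be the fiberwise $1$-homogeneous function on $T^*M$ with $\Sigma=\{\varrho=1\}$. Given $\eps>0$, choose a smooth function $f$ that equals $-\ell(\al)$ near $0$, vanishes on $[1,\infty)$, and satisfies $0\leq f'\leq\ell(\al)+\eps$. By (F4), the Hamiltonian $f\circ\varrho$ has a $1$-periodic orbit in the class $\al$. Up to scaling and reparametrization, this is a closed Reeb orbit of period at most $\ell(\al)+\eps$. It must be $\gamma$, so the period of $\gamma$ is at most $\ell(\al)$. Finally, $\ell(\al)=\inf_xd(x,gx)$ for $g\in\al$.
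\end{proof}

\subsection{Orbit segments}

\begin{lem}\label{lem: qg}
There is $C>0$ such that for all $y\in\tS$ and $t\geq0$,
\[
t-C\leq d(\pi y,\pi\vp^ty)\leq Ct.
\]
Moreover, for each $\sigma>0$ there is $\kappa>0$ such that $d(y,\vp^ty)\leq\kappa$ implies $|t|\leq\sigma$.
\end{lem}

\begin{proof}
The upper bound is clear. Fix $\delta$ and $L$ as in (H2), for $\eps=1$. We may assume $t\geq L$. By (H1), there is an orbit segment of duration in $[L,L']$ that starts $\delta$-close to $\vp^ty$ and ends $\delta$-close to $gy$, for some $g\in G$. By (H2), $g$ translates some orbit by a time at least $t$. By Proposition \ref{prop: axes} we have $g\neq1$ and
\[
t\leq T(g)\leq d(\pi y,g\pi y)\leq d(\pi y,\pi\vp^ty)+C,
\]
where $C$ depends only on $\delta$ and $L'$.

If the last assertion failed, there would be $y_i$ and $t_i$ with $|t_i|>\sigma$ and $d(y_i,\vp^{t_i}y_i)\to0$. The $t_i$ are bounded by the first assertion. After translating by $G$ and passing to a subsequence, we would obtain a closed orbit in $\tS$, which is impossible.
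\end{proof}

The next lemma says that an orbit segment in $\tS$ is essentially determined by approximate positions of its two ends, however long it is.

\begin{lem}\label{lem: tube}
For every $\rho>0$ there is $\delta_0>0$ with the following property. Suppose that $T,T'\geq0$ and
\[
d(y,y')\leq\delta_0,\qquad d(\vp^Ty,\vp^{T'}y')\leq\delta_0.
\]
Then $|T-T'|\leq\rho$, and \eqref{eq: tube} holds for some $s$ with $|s|\leq\rho$.
\end{lem}

\begin{proof}
Let $\eps_0$ be given by (H3). Let $\eps>0$ be small, and take $\delta$ and $L$ from (H2). Choose $\delta_0\leq\min(\eps,\delta/2)$ so small that $d(\vp^{-L}y,\vp^{-L}y')\leq\delta/2$ whenever $d(y,y')\leq\delta_0$.

By (H1), there is an orbit segment $\zeta$ of duration at least $L$ that starts $\delta/2$-close to $\vp^Ty$ and ends $\delta/2$-close to $g\vp^{-L}y$, for some $g\in G$. We can now apply (H2) twice, with the \emph{same} $\zeta$ and $g$. First we close up the segment $\vp^{[-L,T]}y$, and then the segment $\vp^{[-L,T']}y'$. Both applications produce an axis of $g$, so by Proposition \ref{prop: axes} they produce the same orbit $\fo_g$. Hence there are $z\in\fo_g$ and $u\in\R$ with
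\begin{align*}
d(\vp^tz,\vp^ty)&\leq\eps\qquad(0\leq t\leq T),\\
d(\vp^{t+u}z,\vp^ty')&\leq\eps\qquad(0\leq t\leq T').
\end{align*}
It follows that $d(z,\vp^uz)\leq3\eps$ and $d(\vp^Tz,\vp^{T'+u}z)\leq3\eps$. By Lemma \ref{lem: qg}, the numbers $u$ and $T'+u-T$ tend to $0$ with $\eps$, uniformly in the data. So if $\eps$ is small enough, then $|T-T'|\leq\rho$ and $d(\vp^ty,\vp^ty')\leq\eps_0$ on $[0,T]$. Now apply (H3).
\end{proof}

\subsection{The isoperimetric inequality}\label{sec: hyp}

\begin{prop}\label{prop: hyp}
The group $G$ is Gromov hyperbolic.
\end{prop}

\begin{proof}
Fix $\rho\leq1$ so small that $\rho$-close points of $\tS$ project to points of $X$ at distance less than half the injectivity radius. Let $\delta_0$ be given by Lemma \ref{lem: tube}. Below, $A$ and $N$ denote constants that do not depend on the loop to be filled.

\emph{Step 1: thin bigons.} Consider two orbit segments as in Lemma \ref{lem: tube}, with $\pi y=\pi y'$. Form a loop in $X$ from their projections and any path of length at most $2$ joining the final points. We claim that this loop bounds a disc of area at most $A$.

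Indeed, join $\pi\vp^ty$ to $\pi\vp^{t+s}y'$ by the short geodesic, for each $t\in[0,T]$. By \eqref{eq: tube}, the resulting strip has area at most a constant times $\int_0^Te^{-\lambda\min(t,T-t)}\,dt\leq2/\lambda$. Since $|s|\leq1$ and $|T-T'|\leq1$, what remains is a loop of bounded length at each end of the strip. These two loops have fillings of bounded area.

\emph{Step 2: a connected family of chords.} Let $c:[0,l]\to X$ be a smooth loop of unit speed. The map $(y,t)\mapsto\pi\vp^ty$ is a submersion, so
\[
\widehat Z=\{(v,y,t)\in[0,l]\times\tS\times(0,\infty)\mid\pi\vp^ty=c(v)\}
\]
is a manifold of dimension $n+1$, with boundary over $v=0$ and $v=l$. By Sard's theorem, we can choose $p\in X$ with $d(p,c(0))\leq1$ that is a regular value of $(v,y,t)\mapsto\pi y$ on both $\widehat Z$ and $\partial\widehat Z$. We also require that $p$ lies neither on $c$ nor in the $G$-orbit of $c(0)$. The preimage $Z$ of $p$ is a $1$-manifold. It is compact, because on $Z$ the time $t$ is bounded above by Lemma \ref{lem: qg}, and is bounded away from $0$ since $c$ avoids $p$.

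The points of $\partial Z$ over $v=0$ are the Reeb chords from the fiber over $p$ to the fiber over $c(0)$. They are non-degenerate by the choice of $p$. In $M$, they are the chords lying in one component $\mathcal P$ of the path space. Since $M$ is aspherical, $\mathcal P$ is contractible. By (F5), the number of these chords is odd. Hence some component $J$ of $Z$ is an arc with one end over $v=0$ and the other over $v=l$.

\emph{Step 3: shortening the family.} We have no bound on the length of $J$, so we replace it by a short chain. By cocompactness, the preimage in $\tS$ of any closed ball of radius $1$ in $X$ is covered by $N$ open sets of diameter at most $\delta_0$. Fix such a cover $\mathcal B$ for the ball around $p$. For each integer $0\leq i\leq l$, fix such a cover $\mathcal B_i$ for the ball around $c(i)$. The sets
\[
\{(v,y,t)\in J\mid |v-i|<1,\ y\in B,\ \vp^ty\in B'\},\qquad B\in\mathcal B,\ B'\in\mathcal B_i,
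\]
form an open cover of $J$ with at most $N^2(l+1)$ members.

Since $J$ is connected, its two ends are joined by a chain of distinct members in which consecutive ones meet. We obtain points $(v_j,y_j,t_j)\in J$ for $0\leq j\leq k$, where
\[
k\leq N^2(l+1),\qquad v_0=0,\qquad v_k=l,
\]
and consecutive points lie in a common member.

Let $\gamma_j$ be the path $\pi\vp^{[0,t_j]}y_j$ from $p$ to $c(v_j)$. Let $c_j$ be the arc of $c$ traversed from $v_{j-1}$ to $v_j$, which has length at most $2$. By Step 1, each loop $\gamma_{j-1}\,c_j\,\gamma_j^{-1}$ bounds a disc of area at most $A$. Hence $\gamma_0\,c_1\cdots c_k\,\gamma_k^{-1}$ bounds a disc of area at most $Ak$.

The path $c_1\cdots c_k$ is the image under $c$ of a path from $0$ to $l$ in $[0,l]$. It is therefore homotopic to $c$ through a homotopy of zero area. The paths $\gamma_0$ and $\gamma_k$ have bounded length by Lemma \ref{lem: qg}, because their endpoints are at distance at most $1$. So $c$ bounds a disc of area at most $AN^2(l+1)$ plus a constant. This is a linear isoperimetric inequality.
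\end{proof}

\subsection{Endpoints}

We now drop the assumption that $M$ is oriented. By Lemma \ref{lem: qg} and Proposition \ref{prop: hyp}, the orbits project to uniform quasi-geodesics in the hyperbolic space $X$. Their endpoints define a continuous, $G$-equivariant and flow-invariant map
\[
e=(e_-,e_+):\tS\to\partial^2X.
\]

\begin{lem}\label{lem: asymptotic}
We have $e_+(y)=e_+(y')$ if and only if $y$ and $y'$ lie on the same weak stable leaf. The same holds for $e_-$ and weak unstable leaves. If $e(y)=e(y')$, then $y$ and $y'$ lie on the same orbit.
\end{lem}

\begin{proof}
The statement concerns only the lifted flow, so we may assume that $M$ is oriented. Points on the same weak stable leaf clearly have the same forward endpoint. Conversely, suppose that $e_+(y)=e_+(y')$. By the Morse lemma there are $R>0$ and $t_i,t_i'\to\infty$ such that the points $w_i=\vp^{t_i}y$ and $w_i'=\vp^{t_i'}y'$ satisfy $d(w_i,w_i')\leq R$. After passing to a subsequence, there are $g_i\in G$ for which the pairs $(g_i^{-1}w_i,g_i^{-1}w_i')$ converge.

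Fix $\eps>0$, take $i$ large and $j$ much larger than $i$, and put $g=g_jg_i^{-1}$. Then (H2) applies with $k=1$, and with this $g$, both to the segment from $w_i$ to $w_j$ and to the segment from $w_i'$ to $w_j'$. So both segments $\eps$-follow the unique axis $\fo_g$, starting at points $z$ and $\vp^uz$ respectively. By Lemma \ref{lem: qg}, $|u|$ is bounded in terms of $R$, so we may assume that it is less than the duration of both segments. If $u\geq0$, then $d(\vp^uw_i,w_i')\leq2\eps$. If $u<0$, then $d(w_i,\vp^{-u}w_i')\leq2\eps$.

Thus the two orbits come arbitrarily close to each other at arbitrarily late times. Apply Lemma \ref{lem: tube} between one such moment and a sequence of later ones. In the limit, \eqref{eq: tube} shows that the orbits converge exponentially after a time shift. Hence $y$ and $y'$ lie on the same weak stable leaf. The argument for $e_-$ is symmetric.

If $e(y)=e(y')$, then the two orbits are $\delta_0$-close both in the far past and in the far future. Lemma \ref{lem: tube} then shows that $y$ lies in the closure of the orbit of $y'$. This orbit is a closed subset of $\tS$ by Lemma \ref{lem: qg}.
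\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: equivalence}]
The first assertion is Lemma \ref{lem: qg}. That lemma also shows that $\R$ acts freely and properly on $\tS$. So $\tS$ is a principal $\R$-bundle over the orbit space $\mathcal O$. By Lemma \ref{lem: asymptotic}, $e$ induces a continuous injection $\mathcal O\to\partial^2X$.

Suppose that $e(y_i)$ converges in $\partial^2X$. By the Morse lemma, the orbits of the $y_i$ all meet a fixed compact set, so a subsequence converges in $\mathcal O$. Hence the injection is a homeomorphism onto a closed subset.

This subset contains $e(\fo_g)=(g^-,g^+)$ for every $g\neq1$ in the orientation-preserving subgroup of $G$. That subgroup is the fundamental group of a closed aspherical manifold of dimension at least $3$, so it is not virtually cyclic. These pairs are therefore dense, and $\mathcal O\cong\partial^2X$.

Now let $\vp$ and $\psi$ be Anosov Reeb flows on $\Sigma$ and $\Sigma'$, with endpoint maps $e$ and $e'$. We use the averaging argument of \cite{Gro3,Ghy}. The space
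\[
\{(y,y')\in\tS\times\tS'\mid e(y)=e'(y')\}/G
\]
is a principal $\R$-bundle over $\Sigma$, so it has a continuous section. This gives a continuous $G$-equivariant map $F:\tS\to\tS'$ with $e'\circ F=e$. Define a continuous cocycle $\theta$ by
\[
F(\vp^ty)=\psi^{\theta(y,t)}F(y).
\]
By cocompactness, $F$ changes the projection to $X$ by a bounded distance. Lemma \ref{lem: qg} then shows that $|\theta(y,t)|\to\infty$ as $t\to\infty$, uniformly in $y$. The sign is positive, because the forward endpoints agree. Fix $T$ with $\theta(y,T)\geq1$ for all $y$, and set
\[
\Phi(y)=\psi^{\frac1T\int_0^T\theta(y,u)\,du}F(y).
\]
By the cocycle identity, $\Phi(\vp^ty)=\psi^{\Theta(t)}F(y)$, where
\[
\Theta(t)=\frac1T\int_t^{t+T}\theta(y,u)\,du,\qquad\Theta'(t)=\frac{\theta(\vp^ty,T)}{T}\geq\frac1T.
\]
So $\Phi$ maps each orbit bijectively onto the orbit with the same endpoints, preserving its direction. It is therefore a continuous $G$-equivariant bijection. It descends to a continuous bijection between the compact spaces $\Sigma$ and $\Sigma'$, which is the required orbit equivalence.
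\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: topology}]
Asphericity, hyperbolicity and the absence of contractible closed orbits were proved in Propositions \ref{prop: axes} and \ref{prop: hyp}. In particular $G$ is torsion-free. By Theorem \ref{thm: equivalence}, every $g\neq1$ has exactly one axis, namely the orbit with endpoints $(g^-,g^+)$. This gives the count of closed orbits, also when $M$ is not orientable.

It remains to identify $\partial X$. Fix $y\in\tS$, put $x=e_-(y)$, and let $U\cong\R^{n-1}$ be the strong unstable leaf of $y$, with its leaf topology. By Lemma \ref{lem: asymptotic}, the orbits that meet $U$ are those with backward endpoint $x$. By the last assertion of Lemma \ref{lem: qg}, each of them meets $U$ only once. With Theorem \ref{thm: equivalence}, this shows that $e_+:U\to\partial X\setminus\{x\}$ is a continuous bijection.

To see that the inverse is continuous, let $w_i,w\in U$ and $e_+(w_i)\to e_+(w)$. Since $\mathcal O\cong\partial^2X$, there are points $w_i'$ on the orbits of $w_i$ with $w_i'\to w$ in $\tS$. The orbits of $w_i'$ and $w$ are backward asymptotic. By Lemma \ref{lem: tube}, for any $\rho>0$ and all large $i$ they stay $\rho$-close throughout the past, after a time shift of size at most $\rho$. Hence $w_i'$ lies in an arbitrarily small local weak unstable manifold of $w$, and so $w_i\to w$ in $U$.

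Thus the compact Hausdorff space $\partial X$ is the one-point compactification of $\R^{n-1}$, that is, $\partial X\cong S^{n-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A.~Abbondandolo and M.~Schwarz, \emph{On the Floer homology of cotangent bundles}, Comm. Pure Appl. Math. 59 (2006), 254--316.

\bibitem{Abo} M.~Abouzaid, \emph{Symplectic cohomology and Viterbo's theorem}, in: Free loop spaces in geometry and topology, Eur. Math. Soc., 2015.

\bibitem{AFO} P.~Albers, U.~Frauenfelder and A.~Oancea, \emph{Local systems on the free loop space and finiteness of the Hofer--Zehnder capacity}, Math. Ann. 367 (2017), 1403--1428.

\bibitem{BH84} V.~Bangert and N.~Hingston, \emph{Closed geodesics on manifolds with infinite abelian fundamental group}, J. Differential Geom. 19 (1984), 277--282.

\bibitem{BDHO} J.-F.~Barraud, M.~Damian, V.~Humili\`ere and A.~Oancea, \emph{Floer homology with DG coefficients. Applications to cotangent bundles}, arXiv:2404.07953.

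\bibitem{BM} T.~Barthelm\'e and K.~Mann, \emph{Orbit equivalences of $\R$-covered Anosov flows and hyperbolic-like actions on the line}, with an appendix written jointly with J.~Bowden, Geom. Topol. 28 (2024), 867--899.

\bibitem{BO09} F.~Bourgeois and A.~Oancea, \emph{Symplectic homology, autonomous Hamiltonians, and Morse--Bott moduli spaces}, Duke Math. J. 146 (2009), 71--174.

\bibitem{BO13} F.~Bourgeois and A.~Oancea, \emph{The Gysin exact sequence for $S^1$-equivariant symplectic homology}, J. Topol. Anal. 5 (2013), 361--407.

\bibitem{Bow} R.~Bowen, \emph{Periodic orbits for hyperbolic flows}, Amer. J. Math. 94 (1972), 1--30.

\bibitem{Bri} M.~Bridson, \emph{The geometry of the word problem}, in: Invitations to geometry and topology, Oxford Univ. Press, 2002.

\bibitem{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CFHW} K.~Cieliebak, A.~Floer, H.~Hofer and K.~Wysocki, \emph{Applications of symplectic homology II}, Math. Z. 223 (1996), 27--45.

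\bibitem{DJ} M.~Davis and T.~Januszkiewicz, \emph{Hyperbolization of polyhedra}, J. Differential Geom. 34 (1991), 347--388.

\bibitem{Ebe} P.~Eberlein, \emph{When is a geodesic flow of Anosov type? I}, J. Differential Geom. 8 (1973), 437--463.

\bibitem{FH} T.~Fisher and B.~Hasselblatt, \emph{Hyperbolic flows}, Eur. Math. Soc., 2019.

\bibitem{Ghy} \'E.~Ghys, \emph{Flots d'Anosov sur les $3$-vari\'et\'es fibr\'ees en cercles}, Ergodic Theory Dynam. Systems 4 (1984), 67--80.

\bibitem{GroH} M.~Gromov, \emph{Hyperbolic groups}, in: Essays in group theory, Springer, 1987, 75--263.

\bibitem{Gro3} M.~Gromov, \emph{Three remarks on geodesic dynamics and fundamental group}, Enseign. Math. 46 (2000), 391--402.

\bibitem{Gut} J.~Gutt, \emph{The positive equivariant symplectic homology as an invariant for some contact manifolds}, J. Symplectic Geom. 15 (2017), 1019--1069.

\bibitem{Kli} W.~Klingenberg, \emph{Riemannian manifolds with geodesic flow of Anosov type}, Ann. of Math. 99 (1974), 1--13.

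\bibitem{Kni} G.~Knieper, \emph{New results on noncompact harmonic manifolds}, Comment. Math. Helv. 87 (2012), 669--703.

\bibitem{MP} L.~Macarini and G.~P.~Paternain, \emph{Equivariant symplectic homology of Anosov contact structures}, Bull. Braz. Math. Soc. 43 (2012), 513--527.

\bibitem{MS} L.~Macarini and F.~Schlenk, \emph{Positive topological entropy of Reeb flows on spherizations}, Math. Proc. Cambridge Philos. Soc. 151 (2011), 103--128.

\bibitem{PP} G.~P.~Paternain and M.~Paternain, \emph{On Anosov energy levels of convex Hamiltonian systems}, Math. Z. 217 (1994), 367--376.

\bibitem{Rug} R.~Ruggiero, \emph{Expansive dynamics and hyperbolic geometry}, Bol. Soc. Brasil. Mat. 25 (1994), 139--172.

\bibitem{SZ} E.~Shelukhin and J.~Zhang, \emph{Remark on non-contractible closed geodesics and homotopy groups}, arXiv preprint, 2023.

\bibitem{Tai} I.~A.~Taimanov, \emph{Closed geodesics on non-simply-connected manifolds}, Russian Math. Surveys 40 (1985), no.~6, 143--144.

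\bibitem{Vit} C.~Viterbo, \emph{Functors and computations in Floer homology with applications I}, Geom. Funct. Anal. 9 (1999), 985--1033.

\bibitem{Web} J.~Weber, \emph{Noncontractible periodic orbits in cotangent bundles and Floer homology}, Duke Math. J. 133 (2006), 527--568.

\end{thebibliography}

\end{document}
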